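\documentclass[10pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=135mm,textheight=205mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pgl}{PGL}
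\DeclareMathOperator{\SL}{SL}

\title{The unirationality of the spaces of rational curves on del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the Severi varieties of rational curves on a complex del Pezzo surface are all unirational if and only if the surface has degree at least $4$. On every smooth cubic surface, infinitely many of them are of general type. The proof goes through spaces of rational functions with marked divisors in their fibres, which we show to pass from unirational to general type as soon as the interpolation problem defining them becomes overdetermined.
\end{abstract}

\section*{Introduction}
Much of the geometry of a Fano variety is encoded in its spaces of rational curves, and it is natural to ask when these spaces can in turn be parametrized by free parameters. For instance, their rational connectedness is the main hypothesis in the theorem of de Jong, He and Starr \cite{dJHS} on rational points over function fields of surfaces. The first varieties for which the question arises are the del Pezzo surfaces $S$. Here one deals, for $\beta\in\Pic S$, with the Severi varieties
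\[
V_\beta:=\{C\in|\beta| \;:\; C \mbox{ integral of geometric genus } 0\}.
\]
In classical terms, they parametrize rational plane curves having assigned multiplicities at given points.

Testa \cite{Testa} proved that $V_\beta$ is empty or irreducible when $S$ has degree at least $2$. Kim and Pandharipande \cite{KP} showed that the spaces of genus $0$ maps to a homogeneous variety are rational. For quartic del Pezzo surfaces, a description by linear interpolation underlies the work of Das, Lehmann, Tanimoto and Tosteson \cite{DLTT}. In higher dimension several obstructions to unirationality are known. They come from intermediate Jacobians \cite{Castravet, HRS}, from holomorphic two-forms in the case of cubic fourfolds \cite{dJS4}, and from the canonical class in the case of certain hypersurfaces of large dimension \cite{Starr}. The formula of de Jong and Starr \cite{dJS} for the virtual canonical class suggests that general type should be a common behaviour, but by itself it says nothing about the singularities of the moduli spaces. As far as we know, it was an open question whether $V_\beta$ can fail to be unirational on a del Pezzo surface.

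In this paper we answer this question: \emph{the varieties $V_\beta$ are all unirational if and only if $K_S^2\geq 4$} (Theorem \ref{main}). The ``if'' part is elementary and essentially known. For the converse we show that every smooth cubic surface has Severi varieties of general type, of arbitrarily large dimension (Theorem \ref{cubic}). Our first example is a $70$-dimensional family of rational curves of degree $71$.

The proof rests on a reversible construction. A conic bundle structure on $S$ turns a rational curve into a rational function $f$ of some degree $n$. Over each of the $r$ critical values of the conic bundle, the fibre of $f$ splits into a divisor and its residual. We show that, in a suitable numerical range, the curve can be recovered from these data by linear algebra. This reduces the problem to a space $\cH_{n,\bp}$ of rational functions with split fibres, for which we find a sharp threshold. Suppose that the $r$ divisors have the same degree $p\leq (n-\sqrt n)/2$ and that $n\geq 22$. Then $\cH_{n,\bp}$ is unirational for $rp\leq 2n+1$ and of general type for $rp\geq 2n+2$ (Theorem \ref{threshold}).

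To prove the latter statement we write down an explicit pluricanonical form in terms of resultants. We bound its order along an arbitrary divisor of an arbitrary smooth model by resolving the base points of a pencil over a discrete valuation ring. In this way the singularities of a modular compactification never have to be analysed.

The method applies only to classes for which the rational function $f$ is unconstrained. In particular it does not decide the case of the multiples of the hyperplane class on a cubic surface, see Remark \ref{final}.

Section \ref{prelim} fixes the notation and collects some facts on blow-ups. Section \ref{unirat} contains the interpolation construction and treats degree at least $4$. In Section \ref{kodaira} we study the Kodaira dimension of $\cH_{n,\bp}$, and in Section \ref{low} we apply the result to degree at most $3$.

\section{Preliminaries}
\label{prelim}
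We work over $\CC$, and parameter spaces carry their reduced structure. We write $\Pi_d$ for the space of binary forms of degree $d$, viewed as polynomials of degree at most $d$ in $z$. The resultant of two binary forms is denoted by $\Res$.

\subsection{Rational functions with split fibres}
Let $\Rat_n\subset\PP(\Pi_n^{\oplus 2})$ be the affine variety of maps $f=A/B:\PP^1\to\PP^1$ of degree $n$. Fix distinct points $x_1,\dots,x_r\in\CC$ and integers $\bp=(p_1,\dots,p_r)$ with $0\leq p_i\leq n$, and set
\[
\Rat_{n,\bp}:=\{(f,D_1,\dots,D_r) \;:\; f\in\Rat_n,\ 0\leq D_i\leq f^*x_i,\ \deg D_i=p_i\}.
\]
Its points are represented by factorizations
\begin{equation}
\label{factor}
A-x_iB=P_iQ_i,\qquad P_i\in\Pi_{p_i},\quad Q_i\in\Pi_{n-p_i}.
\end{equation}
The multiplication maps $\PP^{p_i}\times\PP^{n-p_i}\to\PP^n$ are finite and flat, hence so is $\Rat_{n,\bp}\to\Rat_n$. In particular, every component of $\Rat_{n,\bp}$ dominates $\Rat_n$. The group $\pgl_2$ acts on the source of $f$ with finite stabilizers, so that there is a geometric quotient
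\[
\cH_{n,\bp}:=\Rat_{n,\bp}/\pgl_2,
\]
affine of pure dimension $2n-2$. For $n\geq3$ the action is generically free on every component.

\subsection{Blow-ups over a discrete valuation ring}
\label{blowups}
Let $O$ be the strict henselization of the local ring of a prime divisor on a smooth variety. We denote by $\KK$ its fraction field, by $v$ the valuation and by $t$ a uniformizer. For a lattice $M\subset\Pi_d\otimes\KK$, let $\ind M\in\ZZ$ be the valuation of the determinant of a basis of $M$.

Let $X\to\PP^1_O$ be a composition of blow-ups at closed points $\nu$, possibly infinitely near. We write $h$ for the pull-back of $\cO(1)$, $X_0$ for the special fibre, and $e_\nu$ for the total transform of the exceptional curve of $\nu$. Then $h\cdot X_0=1$ and $e_\nu^2=-1$, while $h\cdot e_\nu$, $X_0\cdot e_\nu$, $X_0^2$ and $e_\nu\cdot e_{\nu'}$ vanish for $\nu\neq\nu'$. We will use three standard facts.

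\emph{Noether's formula.} For a primitive form $G\in\Pi_d\otimes O$, let $\bar G\sim dh-\sum m_\nu(G)e_\nu$ be the strict transform of its zero divisor. If $\bar G$ and $\bar G'$ are disjoint, then
\begin{equation}
\label{noether}
v(\Res(G,G'))=\sum_\nu m_\nu(G)m_\nu(G').
\end{equation}

\emph{Riemann--Roch.} Let $D=dh-\gamma X_0-\sum m_\nu e_\nu$, with $d\geq0$ and $\gamma,m_\nu\in\ZZ$. Then $H^0(D)$ is a lattice in $\Pi_d\otimes\KK$, the module $H^1(D)$ has finite length $h^1(D)$, and
\begin{equation}
\label{RR}
\ind H^0(D)+h^1(D)=(d+1)\gamma+\sum_\nu\frac{m_\nu(m_\nu+1)}2.
\end{equation}

\emph{Logarithmic derivations.} A local derivation on $X$ is called logarithmic if it preserves the ideal of every component of $X_0$. \'Etale locally, $t$ is a monomial in two local coordinates on $X$. Hence every $\CC$-derivation of $O$ preserving $(t)$ lifts locally to a logarithmic derivation on $X$. The $O$-linear logarithmic derivations form a line bundle $\cT$, dual to $K_{X/O}+(X_0)_{\rm red}-X_0$. At the generic point of a component of $X_0$, it restricts to the tangent sheaf of that component. Set $\epsilon_\nu=1$ if $\nu$ lies on a single component of the special fibre at the moment it is blown up, and $\epsilon_\nu=0$ if it lies on two. The formula for the canonical class of a blow-up gives
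\begin{equation}
\label{logT}
\cT=\cO_X\Big(2h-\sum_\nu\epsilon_\nu e_\nu\Big),
\end{equation}
where $\xi\in\Pi_2\otimes\KK$ is identified with the vector field $\xi\,\partial_z$.

\section{Unirationality in degree at least $4$}
\label{unirat}
In this section we relate rational curves on conic bundles to the spaces $\cH_{n,\bp}$, and we deal with the cases in which both can be parametrized.

\subsection{The interpolation construction}
Let $\cG$ be a vector bundle of rank $2$ on $\PP^1$, and let $\ell_i\subset\cG_{x_i}$ be lines. Let $S$ be the blow-up of the projective bundle of lines in $\cG$ at the points $\ell_1,\dots,\ell_r$. We denote by $E_i$ the exceptional curves and by $F$ the class of a fibre of $S\to\PP^1$. For a class $\beta$ we set
\[
n=\beta\cdot F,\qquad p_i=\beta\cdot E_i,\qquad \delta=\beta\cdot(-K_S-2F),
\]
and we assume $n>0$. Let $\Mor_\beta$ be the space of morphisms $g:\PP^1\to S$ of class $\beta$. Composing $g$ with the projection to $\PP^1$ and setting $D_i=g^*E_i$, we obtain a $\pgl_2$-equivariant map $\Mor_\beta\to\Rat_{n,\bp}$.

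\begin{lemma}
\label{interpolation}
\begin{enumerate}
\item If $\delta\geq-1$, then $\Mor_\beta$ is an open subset of a projective bundle with fibre $\PP^{\delta+1}$ over an open subset of $\Rat_{n,\bp}$.
\item If $\sum p_i\leq 2n+1$, then $\Rat_{n,\bp}$ is irreducible and rational.
\end{enumerate}
\end{lemma}
\begin{proof}
To $(f,D_1,\dots,D_r)$ we associate the vector bundle
\[
\cE=\ker\Big(f^*\cG\longrightarrow\bigoplus_i(\cG_{x_i}/\ell_i)\otimes\cO_{D_i}\Big).
\]
A map $g\in\Mor_\beta$ lying over this point is the same as a line subbundle $\cO(-m)\subset f^*\cG$ along which the point $\ell_i$ pulls back exactly to $D_i$, for all $i$. Here $m$ is determined by $\delta=n\deg\cG+2m-\sum p_i$. Thus $g$ is a section of $\cE(m)$, up to scalars, subject to open conditions. If one such $g$ exists, it gives an exact sequence
\[
0\longrightarrow\cO\longrightarrow\cE(m)\longrightarrow\cO(\delta)\longrightarrow0,
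\]
so that $h^1(\cE(m))=0$ and $h^0(\cE(m))=\delta+2$. Over the open subset of $\Rat_{n,\bp}$ where $h^1(\cE(m))=0$, the spaces $H^0(\cE(m))$ form a vector bundle. This proves (1).

For (2), start from pairwise disjoint divisors $D_i$. Let $\cE'$ be the kernel of the map $\cO^{\oplus2}\to\bigoplus\cO_{D_i}$ with components $(A,B)\mapsto A-x_iB$. The functions $f$ with $D_i\leq f^*x_i$ form an open subset of $\PP H^0(\cE'(n))$, and each of them presents $\cE'(n)$ as an extension of $\cO(2n-\sum p_i)$ by $\cO$. As before, $\Rat_{n,\bp}$ is an open subset of a projective bundle over an open subset of $\prod\PP^{p_i}$.
\end{proof}

\subsection{A rational parametrization}
On a quartic del Pezzo surface the two parts of Lemma \ref{interpolation} can always be applied together; compare \cite{DLTT}.

\begin{theorem}
\label{quartic}
On a del Pezzo surface $S$ of degree at least $4$, every non-empty $V_\beta$ is unirational.
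\end{theorem}
\begin{proof}
After blowing up general points and pulling back $\beta$, we may assume that $S$ is the blow-up of $\PP^2$ at five points. The lines through the first point and the conics through the other four define two conic bundles whose classes add up to $-K_S$. One of them, say $F$, therefore satisfies $\delta\geq0$. If $\beta\cdot F=0$, the curves in $V_\beta$ lie in the fibres and there is nothing to prove. Otherwise, in each of the four singular fibres we contract a component $E_i$ with $p_i\leq n/2$. Then $\sum p_i\leq2n$, and $\Mor_\beta$ is rational by Lemma \ref{interpolation}. An open subset of $\Mor_\beta$ maps onto $V_\beta$.
\end{proof}

\section{The Kodaira dimension of $\cH_{n,\bp}$}
\label{kodaira}
Throughout this section $n\geq22$ and $0<p_i<n$. We put $\rho_i=p_i/n$ and $\rho=(\rho_1,\dots,\rho_r)$. We also fix a rational number $c\in[0,\frac14]$ and consider the quadratic form
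\[
q(u)=\sum_iu_i^2+2c\sum_{i<k}u_iu_k=(1-c)\sum_iu_i^2+c\Big(\sum_iu_i\Big)^2.
\]
Our first aim is the following criterion, which holds for every choice of the points $x_i$.

\begin{proposition}
\label{criterion}
Assume that
\begin{equation}
\label{hyp}
q(a-\rho)>1+\frac1n\quad\mbox{ and }\quad q(a-2\rho)>\frac4n\qquad\mbox{for all }a\in\ZZ^r.
\end{equation}
Then every component $Y$ of $\cH_{n,\bp}$ is of general type.
\end{proposition}

\subsection{A pluricanonical form}
Contract the standard volume form of $\Pi_n^{\oplus2}$ with the Euler field and with the three fields given by a basis of $\mathfrak{sl}_2$. The result is an $\SL_2$-invariant $(2n-2)$-form $\omega$, homogeneous of degree $2n+2$. On the space of solutions of \eqref{factor} we set $R=\Res(A,B)$ and $R_i=\Res(P_i,B)$, and we define
\[
\phi_i=\Res(P_i,Q_i)\,R_i^{2\rho_i-1}R^{-\rho_i^2},\qquad
\psi_{ik}=\Res(P_i,P_k)\,R_i^{-\rho_k}R_k^{-\rho_i}R^{\rho_i\rho_k},
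\]
\begin{equation}
\label{Omega}
\Omega=\frac{\omega}{R^{1+1/n}}\;\prod_i\phi_i^{-1}\prod_{i<k}\psi_{ik}^{2c}.
\end{equation}
None of the resultants vanishes when $f$ is general. Each of $\omega/R^{1+1/n}$, $\phi_i$ and $\psi_{ik}$ is invariant under $\SL_2$, under the rescalings $(P_i,Q_i)\mapsto(\mu P_i,\mu^{-1}Q_i)$, and under the simultaneous rescaling of $A,B,Q_1,\dots,Q_r$. A sufficiently divisible power of $\Omega$ thus descends to a non-zero rational pluricanonical form on $Y$. We can therefore speak of the order $\ord\Omega\in\mathbb{Q}$ along any prime divisor of a smooth projective model of $Y$.

\subsection{The order along a divisor}
Fix such a divisor, and let $O,\KK,v$ be as in Section \ref{blowups}. Choose local coordinates $t=t_1,t_2,\dots,t_{2n-2}$, and put $\partial_1=t\,\partial/\partial t$ and $\partial_k=\partial/\partial t_k$ for $k\geq2$. These derivations extend to $O$, they preserve $(t)$, and
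\begin{equation}
\label{order}
\ord\Omega+1=v\big(\Omega(\partial_1,\dots,\partial_{2n-2})\big).
\end{equation}

Every conic over $\KK$ has a point. Hence the generic point of $Y$ is represented by forms $A,B,P_i,Q_i$ with coefficients in $\KK$. We normalize them so that the pair $(A,B)$ and the forms $P_i$ are primitive. Then $Q_i$ is $t^{\gamma_i}$ times a primitive form, for some $\gamma_i\geq0$. Among all choices of the coordinate $z$ over $\KK$, we take one which minimizes $v(R)$.

We construct $X\to\PP^1_O$ in two steps. First we blow up the base points of the pencil $\langle A,B\rangle$, until $f$ becomes a morphism to $\PP^1_O$. Then we blow up points of $\bar P_i\cap\bar Q_i$, until these curves are disjoint for every $i$. Let $j_\nu$, $a_{i\nu}$ and $b_{i\nu}$ be the multiplicities at $\nu$ of a general member of the pencil, of $\bar P_i$ and of $\bar Q_i$. Thus $j_\nu>0$ in the first step and $j_\nu=0$ in the second. Moreover
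\begin{equation}
\label{half}
j_\nu\leq n/2.
\end{equation}
Indeed, suppose that $z=t=0$ is a base point of multiplicity $j$. Replacing $(A,B)$ by $t^{-j}(A(tz),B(tz))$ changes $v(R)$ by $n^2-2nj$, so $j\leq n/2$ by minimality. Multiplicities do not increase at infinitely near points, and \eqref{half} follows.

We define vectors $s_\nu\in\ZZ^r$ and $u_\nu\in\ZZ^r-j_\nu\rho$, and integers $\sigma_\nu$ and $\gamma$, by
\[
s_{i\nu}=a_{i\nu}+b_{i\nu}-j_\nu,\qquad u_{i\nu}=a_{i\nu}-\rho_ij_\nu,\qquad \sigma_\nu=\sum_is_{i\nu},\qquad\gamma=\sum_i\gamma_i.
\]
Then $L:=f^*\cO(1)=nh-\sum j_\nu e_\nu$, and $f^*x_i=\bar P_i+\bar Q_i+Z_i$, where
\[
Z_i=\gamma_iX_0+\sum_\nu s_{i\nu}e_\nu
\]
is an effective divisor supported on $X_0$. It is contracted by $f$, and it is disjoint from $Z_k$ and $\bar P_k$ for $k\neq i$. The vanishing of $Z_i\cdot L$, $Z_i\cdot Z_k$ and $Z_i\cdot(\bar P_k-\rho_kL)$ reads
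\begin{equation}
\label{orth}
\sum_\nu s_{i\nu}j_\nu=-n\gamma_i,\qquad \sum_\nu s_{i\nu}s_{k\nu}=0,\qquad\sum_\nu s_{i\nu}u_{k\nu}=0\qquad(k\neq i).
\end{equation}

Replacing $A$ and $B$ by general members of the pencil changes $R$ and $R_i$ only by non-zero constants. Hence \eqref{noether} gives
\begin{gather*}
v(R)=\sum_\nu j_\nu^2,\qquad v(R_i)=\sum_\nu a_{i\nu}j_\nu,\qquad v(\Res(P_i,P_k))=\sum_\nu a_{i\nu}a_{k\nu},\\
v(\Res(P_i,Q_i))=p_i\gamma_i+\sum_\nu a_{i\nu}b_{i\nu}.
\end{gather*}
Together with the first relation in \eqref{orth}, this yields
\begin{equation}
\label{values}
v(\phi_i)=\sum_\nu(u_{i\nu}s_{i\nu}-u_{i\nu}^2),\qquad v(\psi_{ik})=\sum_\nu u_{i\nu}u_{k\nu}.
\end{equation}
It remains to estimate the contribution of $\omega$.

\begin{lemma}
\label{volume}
We have
\[
v\big(R\cdot\omega(\partial_1,\dots,\partial_{2n-2})\big)\geq(2n+1)\gamma+\sum_\nu\left(\frac{(2j_\nu+\sigma_\nu)(2j_\nu+\sigma_\nu+1)}2-\epsilon_\nu\right).
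\]
\end{lemma}
\begin{proof}
Consider the map $\Pi_n^{\oplus2}/\langle(A,B)\rangle\to\Pi_{2n}$ sending $(\dot A,\dot B)$ to $\dot AB-A\dot B$. It is an isomorphism when $R\neq0$. Its determinant is a polynomial of degree $2n$ in $(A,B)$, hence a non-zero constant multiple of $R$. Put
\[
W=B\,\partial_zA-A\,\partial_zB,\qquad w_k=B\,\partial_kA-A\,\partial_kB,
\]
where $\partial_k$ acts on the coefficients. The left-hand side of the statement is then the valuation of $\det(W,zW,z^2W,w_1,\dots,w_{2n-2})$. For a lattice $\Lambda$ in the space
\[
U=(\Pi_{2n}\otimes\KK)/W\cdot(\Pi_2\otimes\KK),
\]
let $d(\Lambda)$ be the valuation of the same determinant, with a basis of $\Lambda$ in place of the $w_k$. It is enough to find a lattice $\Lambda$ which contains the classes of the $w_k$ and for which $d(\Lambda)$ is at least the right-hand side.

Let $\cL=\cO_X(2L-\sum Z_i)$, a subsheaf of $f^*T_{\PP^1}$. A logarithmic derivation does not decrease the order of $f-x_i$ along a component of $X_0$. Applied to $f$, it therefore gives a local section of $\cL$. In particular we have an exact sequence
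\[
0\longrightarrow\cT\xrightarrow{\ df\ }\cL\longrightarrow\cN\longrightarrow0,
\]
where $df$ is multiplication by $W$ on the generic fibre. The local logarithmic lifts of $\partial_k$ differ by sections of $\cT$. They thus define a global section of $\cN$, whose restriction to the generic fibre is the class of $w_k$. We let $\Lambda$ be the image of $H^0(\cN)$ in $U$.

We claim that $H^1(\cN)=0$. The morphism $f:X\to\PP^1_O$ is generically finite, so $R^1f_*\cO_X$ has finite support. Since $H^1(\cO_X)=0$ and $H^2(f_*\cO_X)=0$, the Leray spectral sequence shows that $R^1f_*\cO_X=0$. The divisor $D=\sum(\bar P_i+\bar Q_i)$ is finite over $O$, so $R^1f_*\cO_X(D)=0$ as well. As $\cL\cong\cO_X(D+(2-r)L)$, we get $R^1f_*\cL=0$, and therefore $R^1f_*\cN=0$. On the other hand, $f$ is separable on every component of $X_0$ which it does not contract, so $df$ is an isomorphism at the generic point of such a component. Hence the support of $f_*\cN$ is finite over $O$. It follows that $H^1(f_*\cN)=0$, which proves the claim.

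Consequently the cokernel of $H^0(\cL)\to H^0(\cN)$ has length $h^1(\cT)-h^1(\cL)$. If $\Lambda'\subset\Lambda$ is the image of $H^0(\cL)$, we obtain
\[
d(\Lambda)\geq d(\Lambda')-h^1(\cT)+h^1(\cL).
\]
The kernel of $H^0(\cL)\to\Lambda'$ is $W\cdot M$ for some lattice $M\supset H^0(\cT)$. Hence
\[
d(\Lambda')=\ind H^0(\cL)-\ind M\geq\ind H^0(\cL)-\ind H^0(\cT).
\]
We conclude by applying \eqref{RR} to \eqref{logT} and to
\[
\cL=\cO_X\Big(2nh-\gamma X_0-\sum_\nu(2j_\nu+\sigma_\nu)e_\nu\Big).\qedhere
\]
\end{proof}

We now insert Lemma \ref{volume} and \eqref{values} into \eqref{Omega} and \eqref{order}. Since $\sum_\nu 2j_\nu\sigma_\nu=-2n\gamma$ by \eqref{orth}, we find
\[
\ord\Omega+1\geq\gamma+\sum_\nu\Big(j_\nu-\frac{j_\nu^2}n-\epsilon_\nu+\frac{\sigma_\nu}2+\frac{\sigma_\nu^2}2+q(u_\nu)-\sum_iu_{i\nu}s_{i\nu}\Big).
\]
By the last two relations in \eqref{orth}, the last three terms in the bracket have the same sum over $\nu$ as $\frac12(q(u_\nu)+q(u_\nu-s_\nu))$. As $\gamma\geq0$, we arrive at
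\begin{equation}
\label{key}
\ord\Omega+1\geq\sum_\nu\Gamma_\nu,\qquad
\Gamma_\nu=\frac{j_\nu(n-j_\nu)}n-\epsilon_\nu+\frac{\sigma_\nu}2+\frac{q(u_\nu)+q(u_\nu-s_\nu)}2.
\end{equation}

\begin{lemma}
\label{positive}
Assume \eqref{hyp}. Then $\ord\Omega\geq0$, and the inequality is strict if $v(R)>0$.
\end{lemma}
\begin{proof}
We first show that $\Gamma_\nu\geq1$ if $j_\nu=0$, and that $\Gamma_\nu>\frac12$ in all cases. We drop the index $\nu$.

If $j=0$, the point lies over a single $x_i$, and $a_i,b_i\geq1$. Hence
\[
\Gamma=-\epsilon+\tfrac12(a_i+b_i+a_i^2+b_i^2)\geq1.
\]

Let $j\geq1$. On the surface where the point is blown up, the transformed pencil has no fixed components, and all its members have multiplicity at least $j$ at the point. Thus $s_i<0$ forces the member over $x_i$ to contain a component of the special fibre passing through the point. There are $2-\epsilon$ such components, and each belongs to at most one member. Therefore at most $2-\epsilon$ of the $s_i$ are negative.

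If $j=1$, then $s_i\geq-1$ for all $i$, so $-\epsilon+\sigma/2\geq-\frac32$. Both $u$ and $u-s$ lie in $\ZZ^r-\rho$, and \eqref{hyp} gives
\[
\Gamma>\Big(1-\frac1n\Big)-\frac32+\Big(1+\frac1n\Big)=\frac12.
\]
If $j\geq2$, we use
\[
\frac{q(u)+q(u-s)}2\geq\frac{q(s)}4\geq\frac3{16}\sum_is_i^2.
\]
For every integer $m$ we have $\frac12m+\frac3{16}m^2\geq-\frac5{16}$. By \eqref{half}, and since $n\geq22$,
\[
\Gamma\geq2-\frac4n-\epsilon-\frac5{16}(2-\epsilon)\geq\frac{11}{16}-\frac4n>\frac12.
\]

If there are at least two blow-ups, \eqref{key} now gives $\ord\Omega>0$. If there is only one and $j=0$, then $v(R)=0$, and \eqref{key} gives $\ord\Omega\geq0$. If there is none, then $\gamma=0$ by \eqref{orth} and all the resultants in \eqref{Omega} are units. As $\partial_1A$ and $\partial_1B$ are divisible by $t$, we get $\ord\Omega\geq0$ from \eqref{order}.

We are left with the case of a single blow-up with $j\geq1$. The strict transform of the special fibre of $\PP^1_O$ has degree $n-j>0$ with respect to $L$. It is thus not contained in any $Z_i$, which means that all $\gamma_i$ vanish. By \eqref{orth} we get $s=0$, so that
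\[
\ord\Omega\geq\frac{j(n-j)}n-2+q(u),\qquad u\in\ZZ^r-j\rho.
\]
For $j=1,2$ the right-hand side is positive by \eqref{hyp}. For $3\leq j\leq n/2$ it is at least $1-9/n>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
Embed the affine variety $Y$ in an affine space, and let $\bar Y$ be a resolution of its projective closure. The pull-back $E$ of the hyperplane at infinity is a big effective divisor on $\bar Y$.

Suppose that $v(R)=0$ for a prime divisor of $\bar Y$. Then $f$ is an $O$-point of $\Rat_n$, and by finiteness $(f,D_1,\dots,D_r)$ is an $O$-point of $\Rat_{n,\bp}$. The regular functions on $Y$ then have no pole along the divisor, so it is not a component of $E$. By Lemma \ref{positive}, the divisor of $\Omega$ is effective and contains every component of $E$ with positive coefficient. Hence $K_{\bar Y}$ is big.
\end{proof}

\subsection{The threshold}
When the degrees $p_i$ are equal, the criterion applies right after the range covered by Lemma \ref{interpolation}.

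\begin{theorem}
\label{threshold}
Let $n\geq22$ and $\bp=(p,\dots,p)\in\ZZ^r$, with $0<2p\leq n-\sqrt n$. If $rp\leq2n+1$, then $\cH_{n,\bp}$ is unirational. If $rp\geq2n+2$, then every component of $\cH_{n,\bp}$ is of general type.
\end{theorem}
\begin{proof}
The first statement follows from Lemma \ref{interpolation}. Assume $rp\geq2n+2$, so that $r\geq5$. Put
\[
\alpha=\frac pn<\frac12,\qquad \tau=r\alpha\geq2+\frac2n,\qquad c=\frac{1-2\alpha}{2(2-\alpha)}.
\]
Then $0<c\leq\frac14$ and $1-c=\frac3{2(2-\alpha)}$. Moreover
\[
\theta:=(1-c)\alpha+c\tau=\tfrac12+c(\tau-2)>\tfrac12.
\]
We verify \eqref{hyp}. Let $a\in\ZZ^r$ and $m=\sum a_i$. As $\sum a_i^2\geq|m|$, we have
\[
q(a-\rho)\geq(1-c)(|m|-2\alpha m+\tau\alpha)+c(m-\tau)^2.
\]
The right-hand side is
\begin{itemize}
\item at least $\tau\theta$, if $m\leq0$;
\item equal to $1+(\tau-2)\theta$, if $m=1$;
\item at least $(1-c)(2-2\alpha)=1+\frac{1-2\alpha}{2-\alpha}\geq1+\frac1{2\sqrt n}$, if $m\geq2$.
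\end{itemize}
In each case it is greater than $1+1/n$. Next,
\[
q(a-2\rho)\geq(1-c)\,r\min(2\alpha,1-2\alpha)^2.
\]
If $\alpha\leq\frac14$, this is at least $3\tau\alpha>6/n$. If $\alpha\geq\frac14$, then $1-c\geq\frac67$ and $(1-2\alpha)^2\geq1/n$, so it is at least $30/(7n)>4/n$. Proposition \ref{criterion} applies.
\end{proof}

\section{Non-unirationality in degree at most $3$}
\label{low}
Let $S$ be any smooth cubic surface, with hyperplane class $H=-K_S$. The conics residual to two skew lines form two pencils $|F|$ and $|F'|$. They present $S$ as the blow-up of $\PP^1\times\PP^1$ at five points, lying in distinct fibres of either projection. We are thus in the setting of Section \ref{unirat}, with $r=5$ and $H=2F+2F'-\sum E_i$.

\begin{theorem}
\label{cubic}
Let $\beta=pH+kF+lF'$, where $k,l\geq0$ and $1\leq p\leq2k+1$. Then $V_\beta$ is non-empty of dimension $3p+2k+2l-1$, and the following hold.
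\begin{enumerate}
\item If $p\leq2l+1$, then $V_\beta$ is unirational.
\item If $2l+2\leq p\leq\binom l2$, then $V_\beta$ dominates a variety of general type of dimension $4p+2l-2$.
\item If $2l+2\leq p\leq\binom l2$ and $p=2k+1$, then $V_\beta$ is of general type.
\end{enumerate}
\end{theorem}
\begin{proof}
With respect to $F$, the invariants of $\beta$ are
\[
n=2p+l,\qquad p_1=\dots=p_5=p,\qquad\delta=2k-p\geq-1.
\]
General tangent plane sections of $S$ and general members of $|F|$ and $|F'|$ are free rational curves. Take one tangent plane section and attach to it, at distinct points, $p-1$ further ones, $k$ members of $|F|$ and $l$ members of $|F'|$. A tree of free rational curves can be smoothed \cite[II.7.6]{Kollar}, so $\Mor_\beta\neq\emptyset$.

By Lemma \ref{interpolation}, each component of $\Mor_\beta$ is birational to a $\PP^{\delta+1}$-bundle over a component of $\Rat_{n,\bp}$. For a general member $g$, the function $f$ is therefore general in $\Rat_n$. Its monodromy group is the full symmetric group, so $f$ has no non-trivial factorization. If $g$ were not birational onto its image, this image would then be a section of the conic bundle, and $n$ would divide $\beta\cdot E_i=p$. This is impossible, since $0<p<n$.

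Hence $V_\beta$ is non-empty, and it is irreducible by \cite{Testa}. It is birational to the quotient of $\Mor_\beta$ by $\pgl_2$. Thus it has dimension $2n-1+\delta$, and it dominates a component of $\cH_{n,\bp}$, birationally if $\delta=-1$.

The inequality $p\leq2l+1$ is equivalent to $5p\leq2n+1$. In this case $\Mor_\beta$ is rational by Lemma \ref{interpolation}, which proves (1). The inequalities in (2) are equivalent to $5p\geq2n+2$ and $(n-2p)^2\geq n$. They force $l\geq6$ and $p\geq14$, so $n\geq22$. Now (2) and (3) follow from Theorem \ref{threshold}.
\end{proof}

For every $l\geq6$ there is an odd integer $p$ with $2l+2\leq p\leq\binom l2$. Hence case (3) occurs for infinitely many classes, the first of which is $\beta=15H+7F+6F'$, of degree $71$.

\begin{theorem}
\label{main}
Let $S$ be a del Pezzo surface. The non-empty Severi varieties $V_\beta$ are all unirational if and only if $K_S^2\geq4$. If $K_S^2\leq3$, they include varieties of general type of arbitrarily large dimension.
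\end{theorem}
\begin{proof}
By Theorems \ref{quartic} and \ref{cubic}, only the degrees $1$ and $2$ remain. In these cases $S$ is the blow-up of a smooth cubic surface at one or two points. The general curve in a family of Theorem \ref{cubic} is free, so it avoids these points \cite[II.3.7, II.3.10]{Kollar}. Pulling back $\beta$ to $S$ therefore does not change the birational type of $V_\beta$.
\end{proof}

\begin{remark}
\label{final}
The failure of unirationality on a cubic surface is not confined to classes with equal multiplicities. The ample class $\beta_0=46H+24F+8F'$ has $\delta>0$ and $\rho_i=0.46$ for all $i$. With $c=0$ we get $q(a-\rho)\geq1.058$ and $q(a-2\rho)\geq0.032$ for all $a\in\ZZ^5$. Hence \eqref{hyp} holds for all classes $\beta$ of large degree in an open cone around $\beta_0$. By Lemma \ref{interpolation} and Proposition \ref{criterion}, every non-empty $V_\beta$ in this range dominates a positive-dimensional variety of general type, and in particular it is not rationally connected.

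On the other hand, the class $mH$ has $\delta=-m$ with respect to each of the $27$ conic bundles. For $m\geq2$ the corresponding Severi variety does not dominate a component of $\cH_{n,\bp}$, and our argument does not determine its Kodaira dimension.
\end{remark}

\end{document}
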